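\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\BX{\mathbb{X}}
\newcommand\BG{\mathbb{G}}
\newcommand\BK{\mathbb{K}}
\newcommand\BR{\mathbb{R}}
\newcommand\fra{\mathfrak{a}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frk{\mathfrak{k}}
\newcommand\frp{\mathfrak{p}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\la{\lambda}
\newcommand\vep{\varepsilon}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\One{\mathbf{1}}
\newcommand\opn[2]{|\!|\!|#1|\!|\!|_{#2}}
\newcommand\wpn[1]{[\![#1]\!]}
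\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}

\title[Oscillation of spherical multipliers]{Oscillation of spherical multipliers \\ and the Marcinkiewicz problem \\ on noncompact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $p\neq 2$, every $L^p$ spherical multiplier on an irreducible symmetric space of the noncompact type has vanishing mean oscillation at infinity. The rate is logarithmic, uniform up to the walls of the Weyl chamber, and sharp on the hyperbolic plane. As a consequence, the Marcinkiewicz multiplier theorem fails on every symmetric space of the noncompact type that is not a product of rank one spaces. We also characterise the quotients of invariant differential operators on an irreducible space that are bounded on $L^p$ for some $p\neq 2$.
\end{abstract}

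\maketitle

\section{Introduction}

There are two classical criteria for a bounded function $m$ to be an $L^p$ Fourier multiplier on $\BR^n$. The criterion of Mihlin and H\"ormander \cite{Ho1} requires
$$
|D^I m(\xi)|\leq C\,|\xi|^{-|I|},
$$
so that $m$ is almost constant on any ball whose radius is small compared with its distance from the origin. The criterion of Marcinkiewicz allows $m$ to vary quickly near the co-ordinate hyperplanes, as $\xi_1^2/(1+\xi_1^2)$ does. Nothing of either kind is necessary: $\cos\xi_1$ is a multiplier for every $p$, and it oscillates as much at infinity as it does near the origin.

Now let $\BX=\BG/\BK$ be a symmetric space of the noncompact type (notation is explained in Section~\ref{s: background}). A $\BG$-invariant bounded operator $B$ on $L^2(\BX)$ is determined by its \emph{spherical multiplier} $m_B$, a bounded Weyl-invariant function on $\fra^*$. If $B$ is bounded on $L^p(\BX)$, we call $m_B$ an \emph{$L^p$ multiplier} and write $\opn{B}{p}$ for the operator norm. J.-L.~Clerc and E.M.~Stein \cite{CS} found the basic necessary condition: if $p\neq2$, then an $L^p$ multiplier is bounded and holomorphic in a tube $T_p$ around $\fra^*$. This reflects the large scale geometry of $\BX$, and it does not distinguish high frequencies from low ones. Sufficient conditions are the subject of many papers, among them \cite{CS,ST1,AL,A,GMM,I1,I2,MV,Wr}. Most of them combine holomorphy with a condition of H\"ormander type at infinity.

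S.~Meda and B.~Wr\'obel \cite{MW} proved a theorem of Marcinkiewicz type on products of rank one spaces, and proposed to study such conditions on spaces of higher rank in general. Let $\alpha_1,\dots,\alpha_\ell$ be the simple roots, and use $\la_i=\langle\alpha_i,\la\rangle$ as co-ordinates. The strongest natural condition of Marcinkiewicz type asks that $m$ be Weyl-invariant and holomorphic in the largest tube $T_1$, and that for all $j_1,\dots,j_\ell$
\begin{equation}\label{f: Marc}
\bigl|\partial_{\la_1}^{j_1}\cdots\partial_{\la_\ell}^{j_\ell}m(\la)\bigr|
\leq C_j\,\prod_{i=1}^\ell(1+|\la_i|)^{-j_i}
\qquad \forall\la\in T_1:\ \operatorname{Re}\la\in\overline{\fra^+}.
\end{equation}
On a product of two rank one spaces such an $m$ is an $L^p$ multiplier for all $p$ in $(1,\infty)$ by \cite[Theorem~1.1]{MW}, and it is noted there that the proof extends to any number of factors.

We shall show that there are no other spaces with this property. The reason is a second necessary condition, which holds for all multipliers and concerns high frequencies. Denote by $\nu$ the Plancherel measure and by $\cB(\la,h)$ the ball in $\fra^*$ with centre $\la$ and radius $h$, and set
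$$
\osc(m;\la,h):=\inf_{c\in\mathbb{C}}\Big[\frac1{\nu(\cB(\la,h))}\int_{\cB(\la,h)}|m-c|^2\wrt\nu\Big]^{1/2}.
$$

\begin{theorem}\label{t: main}
Suppose that $\BX$ is an irreducible symmetric space of the noncompact type, of any rank, and that $p$ is in $(1,\infty)\setminus\{2\}$. Then there exists a constant $C$ such that the following hold for every $\BG$-invariant operator $B$ bounded on $L^p(\BX)$, every $\la$ in $\fra^*$ and every $h>0$:
\begin{enumerate}
\item[(i)] $|\nabla m_B(\la)|\leq C\,\opn{B}{p}\,\big[\log(2+|\la|)\big]^{-|1/p-1/2|}$;
\item[(ii)] $\osc(m_B;\la,h)\leq C\,\opn{B}{p}\,\big[\log(2+|\la|/h)\big]^{-|1/p-1/2|}$.
\end{enumerate}
\end{theorem}

\noindent
Thus, on an irreducible space, a weak form of H\"ormander's condition is \emph{necessary}: every multiplier is almost constant, in the mean, on balls of radius $o(|\la|)$, wherever they lie with respect to the walls. On a reducible space the estimates hold in each factor separately (Remark~\ref{r: reducible}). Both rates are optimal on the hyperbolic plane when $4/3\leq p\leq4$ (Proposition~\ref{p: sharp}).

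\begin{corollary}\label{c: Marc}
Suppose that $\BX$ has an irreducible factor of rank at least two. Denote by $\Sigma_0^+$ the set of indivisible positive roots of that factor, and set
\begin{equation}\label{f: example}
m(\la):=\prod_{\alpha\in\Sigma_0^+}\frac{\langle\alpha,\la\rangle^2}{A^2+\langle\alpha,\la\rangle^2},
\qquad\text{where } A>|\rho|\max_{\alpha}|\alpha|.
\end{equation}
Then $m$ satisfies \eqref{f: Marc}, but it is an $L^p$ multiplier only for $p=2$.
\end{corollary}

\noindent
The operator in Corollary~\ref{c: Marc} is a quotient of two invariant differential operators. For such quotients Theorem~\ref{t: main} leads to a necessary and sufficient condition, because a power rate in place of the logarithmic one already implies boundedness for $p$ near $2$.

\begin{theorem}\label{t: rational}
Suppose that $\BX$ is irreducible. The following hold:
\begin{enumerate}
\item[(i)] if $m$ is Weyl-invariant, bounded and holomorphic in some tube around $\fra^*$, and $\osc(m;\la,h)\leq C\,(h/|\la|)^{\theta}$ for some $\theta>0$ and all $\la\neq0$ and $h>0$, then $m$ is an $L^p$ multiplier for all $p$ in a neighbourhood of $2$;
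\item[(ii)] if $P$ and $Q$ are Weyl-invariant polynomials and $Q$ has no zeros in $\fra^*$, then $P/Q$ is an $L^p$ multiplier for some $p\neq2$ if and only if it is bounded and holomorphic in some tube around $\fra^*$ and extends continuously to the sphere at infinity of $\fra^*$.
\end{enumerate}
\end{theorem}

\noindent
We do not determine the exact interval of exponents in Theorem~\ref{t: rational}, nor the best rate in Theorem~\ref{t: main} for each individual $\BX$ and $p$.

Theorem~\ref{t: main} descends from C.~Fefferman's use of Besicovitch sets to disprove the ball multiplier conjecture \cite{F}; see \cite{ST2} for an early counterpart on compact Lie groups. The closest earlier result is due to M.~de la Salle \cite{dlS}. He proved that the $j$th Littlewood--Paley piece of the profile of a radial $L^p$ multiplier on $\BR^d$, $d\geq2$, is $O(j^{-|1/p-1/2|})$; see also \cite{FdlS}. For measures, the smoothing effect of irreducibility goes back to D.L.~Ragozin \cite{R}.

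The main difficulty in our setting is uniformity near the walls. There waves no longer travel along thin tubes, and the asymptotic expansions of spherical functions degenerate. We avoid these expansions altogether. We cut a function into pieces by means of a wave packet transform on the Lie algebra of $\BG$, in the spirit of \cite{CF,NV}. This transform commutes with $B$, and each piece is concentrated near a proper totally geodesic submanifold. We then construct a family of isometries that compresses this submanifold near one point, without compressing it elsewhere. Irreducibility is needed only for this construction.

Section~\ref{s: background} collects notation and some geometric lemmata. In Section~\ref{s: weighted} we obtain weighted $L^2$ estimates for invariant operators that are bounded on $L^p$. In Section~\ref{s: statement} we state the main estimate and deduce Theorem~\ref{t: main} from it by splitting $B$. The main estimate is proved in Section~\ref{s: packets}. Section~\ref{s: consequences} contains the proofs of Corollary~\ref{c: Marc} and Theorem~\ref{t: rational}, and the example that shows sharpness.

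The letters $C$ and $c$ stand for positive constants whose values may change from line to line. In Sections~\ref{s: background}--\ref{s: packets} they depend only on $\BX$ and $p$, unless we say otherwise.

\section{Background and preliminary results}\label{s: background}

\subsection{Preliminaries on symmetric spaces}
The facts recalled here may be found in \cite{H1,H2,GV}. Let $\BG$ be a connected semisimple Lie group with finite centre and no compact factors, $\BK$ a maximal compact subgroup, and $\frg=\frk\oplus\frp$ the Cartan decomposition. We write $\xi=\xi_\frk+\xi_\frp$ accordingly. We endow $\frg$ with the inner product that agrees with the Killing form on $\frp$, agrees with its negative on $\frk$, and makes $\frk$ and $\frp$ orthogonal. For $Z$ in $\frp$ the operator $\ad Z$ is symmetric and interchanges $\frk$ and $\frp$. We denote by $o$ the origin of $\BX$, by $\frk_x$ the isotropy algebra of $x$, by $|x|$ the distance from $x$ to $o$, and by $\cL$ the positive Laplace--Beltrami operator.

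Let $\fra$ be a maximal abelian subspace of $\frp$, which we identify with $\fra^*$. The symbols $W$, $\fra^+$, $m_\alpha$ and $\rho$ denote the Weyl group, the positive chamber, the multiplicity of the root $\alpha$ and the half sum of the positive roots with multiplicities. If $\BX$ is irreducible, then its root system is irreducible. We set
$$
\gamma:=|1/p-1/2| \qquad\text{and}\qquad \omega(s):=[\log(2+s)]^{-\gamma}\quad\forall s\geq0,
$$
and note that
\begin{equation}\label{f: omega}
\omega(hs)\leq C\,[1+\log(1/h)]\,\omega(s)\qquad\forall h\in(0,1].
\end{equation}
The tube $T_p$ consists of the $\la$ in $\fra^*_{\mathbb{C}}$ whose imaginary part lies in the interior of the convex hull of $2\gamma\,W\rho$. The theorem of Clerc and Stein gives $|m_B|\leq\opn{B}{p}$ on $T_p$.

We call $\BK$-invariant functions on $\BX$ \emph{radial}, and denote by $\widetilde v$ the spherical transform of $v$. We normalise $\nu$ so that $\|v\|_2=\|\widetilde v\|_{L^2(\nu)}$. By the Gindikin--Karpelevich formula, the density of $\nu$ is comparable to $\prod_\alpha\vartheta_\alpha(|\langle\alpha,\la\rangle|)$. Here the product runs over the indivisible positive roots and $\vartheta_\alpha(s)=s^2(1+s)^{m_\alpha+m_{2\alpha}-2}$. Hence
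$$
\nu(\cB(\la,h))\asymp h^\ell\prod_\alpha\vartheta_\alpha(|\langle\alpha,\la\rangle|+h),
$$
and $\nu$ is a \emph{doubling} measure.

\begin{lemma}\label{l: Nikolskii}
If $a>0$ and $v$ is a radial function in $L^2(\BX)$ supported in $\{|x|\leq a\}$, then
$$
|\widetilde v(\la)|+a^{-1}|\nabla\widetilde v(\la)|\leq C\,\nu(\cB(\la,1/a))^{-1/2}\,\|v\|_2\qquad\forall\la\in\fra^*.
$$
\end{lemma}

\begin{proof}
By density we may assume that $v$ is smooth. Set $\mu(\la):=\nu(\cB(\la,1/a))^{1/2}$ and $S:=\sup\mu\,|\widetilde v|$, which is finite. The doubling property gives $\mu(\la)\leq C(1+a|\la-\la'|)^N\mu(\la')$ for some $N$. Since $\widetilde v$ is of exponential type $a$, it is reproduced by convolution with $a^\ell\Psi(a\,\cdot)$, for a fixed Schwartz function $\Psi$. Therefore $\mu\,|\nabla\widetilde v|\leq CaS$. Choose $\la'$ such that $\mu(\la')|\widetilde v(\la')|\geq S/2$. Then $\mu(\la')|\widetilde v|\geq S/4$ on $\cB(\la',c/a)$, and the doubling property yields $\|v\|_2^2=\int|\widetilde v|^2\wrt\nu\geq cS^2$.
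\end{proof}

\subsection{Isometries in normal co-ordinates}
We identify $\BX$ with $\frp$ by the map $Z\mapsto\exp(Z)\cdot o$. Thus $g\cdot Z$ is an element of $\frp$, and $|Z-Z'|$ always denotes the Euclidean distance. The Riemannian measure is $J(Z)\wrt Z$, where
\begin{equation}\label{f: J}
J(Z)=\det\nolimits_{\frp}\frac{\sinh\ad Z}{\ad Z}\geq c\,\e^{c_0|Z|}
\end{equation}
for some $c_0>0$. Define the projection $P_Z:\frg\to\frp$ by
$$
P_Z\xi:=\xi_\frp-\tanh(\ad Z)\,\xi_\frk .
$$
It is bounded uniformly in $Z$. Indeed, by the spectral theorem,
\begin{equation}\label{f: tanh}
c\,\frac{|[Z,\xi]|}{\max(|Z|,1)}\leq|\tanh(\ad Z)\,\xi|\leq C\min(|Z|,1)\,|\xi|.
\end{equation}

\begin{lemma}\label{l: displacement}
The isotropy algebra of $Z$ is $\{Y+\tanh(\ad Z)Y:Y\in\frk\}$. Furthermore, there exists $c>0$ such that if $|\xi|\leq c$, then $\exp\xi$ acts on $\frp$ as a $2$-bi-Lipschitz map, and
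$$
|\exp\xi\cdot Z-Z|\geq\tfrac12\,|P_Z\xi|\qquad\forall Z\in\frp .
$$
\end{lemma}

\begin{proof}
Identify the tangent space at $\exp(Z)\cdot o$ with $\frp$ by means of $\exp Z$. The Killing field of $\xi$ at this point is $(\e^{-\ad Z}\xi)_\frp=\cosh(\ad Z)P_Z\xi$, and the differential of the co-ordinate map is $\sinh(\ad Z)/\ad Z$. Hence in normal co-ordinates the Killing field is
$$
\xi^*(Z)=(\ad Z\coth\ad Z)\,P_Z\xi=(\ad Z\coth\ad Z)\,\xi_\frp+[\xi_\frk,Z].
$$
This gives the first assertion. Since $s\coth s\geq1$, it also gives $|\xi^*(Z)|\geq|P_Z\xi|$. The function $s\coth s$ is Lipschitz on $\BR$, and so defines a Lipschitz map on symmetric matrices for the Hilbert--Schmidt norm. Thus $\xi^*$ is Lipschitz on all of $\frp$, with constant $C|\xi|$. By Gronwall's inequality its time one flow is $\e^{C|\xi|}$-bi-Lipschitz, and $|\exp\xi\cdot Z-Z-\xi^*(Z)|\leq(\e^{C|\xi|}-1)\,|\xi^*(Z)|$.
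\end{proof}

\subsection{The case where $\BX$ is irreducible}
Let $\beta$ be a simple root, and let $H_\beta$ be the vector in $\fra$ at which $\beta$ equals $1$ and the other simple roots vanish. Write $\frk_1\oplus\frp_1$ for the centraliser of $H_\beta$ in $\frg$, and $\frp_2$ for the orthogonal complement of $\frp_1$ in $\frp$. In the root space decomposition $\frp=\fra\oplus\sum_{\alpha>0}\frp_\alpha$, the space $\frp_2$ is the sum of the $\frp_\alpha$ for which $\beta$ occurs in $\alpha$. We write $Z=Z_1+Z_2$ accordingly. As a subset of $\BX$, the space $\frp_1$ is the orbit of $o$ under the connected group with Lie algebra $\frk_1\oplus\frp_1$.

\begin{lemma}\label{l: Levi}
Suppose that $\BX$ is irreducible. There exists $c_1$ in $(0,1)$ such that the following hold:
\begin{enumerate}
\item[(i)] for every unit vector $H$ in $\overline{\fra^+}$ there is a simple root $\beta$ such that $|[Z,H]|\geq c_1|Z_2|$ for all $Z$ in $\frp$;
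\item[(ii)] for every simple root $\beta$ there are finitely many pairs $(e,Y)$ of unit vectors in $\frp_2\times\frk$ such that each $Z$ with $|Z_2|\leq c_1|Z|$ satisfies, for at least one of them,
\begin{equation}\label{f: transversal}
\langle P_ZY,e\rangle\geq c_1\min(|Z|,1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (i), choose $\beta$ with $\beta(H)$ maximal, so that $\beta(H)\geq c$. Then $|[Z,H]|^2=\sum_{\alpha>0}\alpha(H)^2|Z_\alpha|^2\geq\beta(H)^2|Z_2|^2$.

Next we prove (ii). We claim that if $Z$ in $\frp_1$ commutes with $\frp_2$, then $Z=0$. The connected group with Lie algebra $\frk_1$ preserves $\frp_2$ and conjugates $Z$ into $\fra$, so we may assume that $Z$ is in $\fra$. Then every root in which $\beta$ occurs vanishes at $Z$. The sum of the simple roots along a path in the Dynkin diagram is a root, and every simple root is joined to $\beta$ by a path. Hence all simple roots vanish at $Z$, and the claim follows.

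By compactness and homogeneity, if $|Z_2|\leq c|Z|$, then $|[Z,e]|\geq c|Z|$ for some $e$ in a fixed orthonormal basis of $\frp_2$. By \eqref{f: tanh}, the vector $\tanh(\ad Z)e$ of $\frk$ has length at least $c\min(|Z|,1)$. Since $\langle P_ZY,e\rangle=-\langle Y,\tanh(\ad Z)e\rangle$, we may choose $Y$ or $-Y$ in a fixed orthonormal basis of $\frk$.
\end{proof}

\section{Weighted estimates for convolution operators}\label{s: weighted}

In this section $\BX$ is irreducible, $1<p<2$, and $B$ is a $\BG$-invariant operator with $\opn{B}{p}\leq1$. With $c_0$ as in \eqref{f: J}, we use the weight
$$
\varpi(x):=\e^{c_0\gamma|x|}.
$$

\subsection{An averaging principle}
The following lemma uses the Hilbert space valued extension of $B$, as do the arguments of Herz \cite{He} and Fefferman \cite{F}.

\begin{lemma}\label{l: averaging}
Let $Q$ be a bounded Borel subset of $\frp$ of positive Lebesgue measure $|Q|$, and let $q\mapsto g_q$ be a Borel map from $Q$ to $\BG$ with $|g_q\cdot o|\leq1$. Suppose that $A$, $E$ and $\Omega$ are Borel subsets of $\BX$, that $E$ is bounded, that $g_q\cdot A\subset E$ for all $q$, and that for some $\kappa>0$
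\begin{equation}\label{f: expanding}
|g_q\cdot Z-g_{q'}\cdot Z|\geq\kappa\,|q-q'|\qquad\forall q,q'\in Q\quad\forall Z\in\Omega.
\end{equation}
Then every $f$ in $L^2(\BX)$ that vanishes outside $A$ satisfies
$$
\|\varpi\,Bf\|_{L^2(\Omega)}\leq C_\kappa\,\big(|E|/|Q|\big)^\gamma\,\|f\|_2,
$$
where $|E|$ is the Riemannian measure of $E$.
\end{lemma}

\begin{proof}
Set $\cS v(x):=\big[|Q|^{-1}\int_Q|v(g_q^{-1}\cdot x)|^2\wrt q\big]^{1/2}$. By the Marcinkiewicz--Zygmund theorem, $B$ acts with the same norm on $L^p$ functions with values in $L^2(Q)$. The function $\cS f$ vanishes outside $E$, and $\|\cS f\|_2=\|f\|_2$. Since $B$ is invariant, H\"older's inequality gives
$$
\|\cS Bf\|_p\leq\|\cS f\|_p\leq|E|^\gamma\,\|f\|_2 .
$$
Let $v$ be a bounded function that vanishes outside a bounded subset of $\Omega$. Translate both $Bf$ and $v$ by $g_q$ and average over $q$. We obtain
$$
|\langle Bf,v\rangle|\leq\int_\BX\cS Bf\;\cS v\leq|E|^\gamma\,\|f\|_2\,\|\cS v\|_{p'}.
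$$
For $z$ in $\Omega$, consider the image of the normalised measure of $Q$ under $q\mapsto g_q\cdot z$. By \eqref{f: expanding} it has density at most $C_\kappa/|Q|$ with respect to Lebesgue measure, and it is carried by $\{|x|\geq|z|-1\}$. By \eqref{f: J}, its density $\varrho_z$ with respect to the Riemannian measure is at most $C_\kappa\,\e^{-c_0|z|}/|Q|$. Since $\|\varrho_z\|_1=1$ and $1-2/p'=2\gamma$,
$$
\|\varrho_z\|_{p'/2}\leq\|\varrho_z\|_\infty^{2\gamma}\leq C_\kappa\,|Q|^{-2\gamma}\,\varpi(z)^{-2}.
$$
Now $(\cS v)^2=\int_\Omega|v(z)|^2\varrho_z\wrt z$, so Minkowski's inequality gives $\|\cS v\|_{p'}\leq C_\kappa|Q|^{-\gamma}\|v/\varpi\|_2$. The lemma follows by duality.
\end{proof}

\begin{corollary}\label{c: basic}
If $f$ is supported in $\{|x|\leq1\}$, then $\|\varpi\,Bf\|_2\leq C\,\|f\|_2$.
\end{corollary}

\begin{proof}
Let $Q$ be the ball in $\frp$ with centre $0$ and a small radius $\vep$, and let $g_q=\exp q$. Then $g_q^{-1}g_{q'}=\exp\xi$, where $\xi=q'-q+O(\vep|q'-q|)$. Hence $|P_Z\xi|\geq|q'-q|/2$ for all $Z$. By Lemma~\ref{l: displacement}, \eqref{f: expanding} holds with $\Omega=\BX$. Now take $E=\{|x|\leq2\}$.
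\end{proof}

\subsection{A Besicovitch family of isometries}
The next lemma is a variant of Keich's construction of Besicovitch sets \cite{K}. The monotonicity in (i) will make the construction stable under perturbations.

\begin{lemma}\label{l: staircase}
For every $\eta$ in $(0,1/2)$ there exists a Borel function $\sigma:[0,1)\to[-1,1]$ such that the following hold:
\begin{enumerate}
\item[(i)] $u\mapsto\sigma(u)+u$ is nondecreasing;
\item[(ii)] if $|y|\leq1/2$ and $M\geq1$, then the $M\eta$-neighbourhood of $S_y:=\{\sigma(u)+yu:0\leq u<1\}$ has measure at most $CM/\log(1/\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the integer part of $\log_2(1/\eta)$, and let $y_i:=\max(1-2i/N,-1)$. Write $u=\sum_{i\geq1}u_i2^{-i}$ in binary form, with infinitely many digits equal to $0$, and set
$$
\sigma(u):=\sum_{i\geq1}u_i\,2^{-i}\,y_i .
$$
The sequence $1+y_i$ is nonnegative and nonincreasing, so $2^{-k}(1+y_k)\geq\sum_{i>k}2^{-i}(1+y_i)$. We obtain (i) by looking at the first digit at which two numbers differ.

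Given $y$, choose $k$ with $0\leq k\leq3N/4+1$ and $|y_k+y|\leq2/N$. Then
$$
\sum_{i>k}2^{-i}\,|y_i+y|\leq\frac2N\sum_{i>k}2^{-i}(i-k+1)=\frac6N\,2^{-k}.
$$
Thus $S_y$ is covered by $2^k$ intervals of length $12\cdot2^{-k}/N$. Its $M\eta$-neighbourhood has measure at most $12/N+2^{k+1}M\eta\leq12/N+4M\,2^{-N/4}$.
\end{proof}

\begin{proposition}\label{p: Besicovitch}
There exist $\vep$ in $(0,1)$ and $C$ with the following property. Let $\beta$ be a simple root, $0<t\leq1$ and $0<\delta<1/2$, and set
$$
A:=\{Z:|Z|\leq\vep t,\ |Z_2|\leq\delta t\},\qquad
\Omega:=\{Z:|Z|\geq t,\ |Z_2|\leq c_1|Z|\}.
$$
If $f$ vanishes outside $A$, then
$$
\|\varpi\,Bf\|_{L^2(\Omega)}\leq C\,[\log(1/\delta)]^{-\gamma}\,\|f\|_2 .
$$
\end{proposition}

\begin{proof}
The constants in Steps 1 and 2 below are independent of $\vep$, $t$ and $\delta$. We choose $\vep$ small in terms of them. By Corollary~\ref{c: basic} we may assume that $\eta:=\delta^{1/2}\leq\vep$. By Lemma~\ref{l: Levi}~(ii) we may replace $\Omega$ by its subset on which \eqref{f: transversal} holds for one fixed pair $(e,Y)$.

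Let $\sigma$ be as in Lemma~\ref{l: staircase}, and let $a:=c_1/2$. Denote by $Q$ the set of all $q=V+U^\perp+\eta tu\,e$, where
$$
V\in\frp_1,\quad|V|\leq\vep t,\qquad U^\perp\in\frp_2\cap e^\perp,\quad|U^\perp|\leq\eta t,\qquad0\leq u<1 .
$$
Thus $|Q|\asymp(\vep t)^{\dim\frp_1}(\eta t)^{\dim\frp_2}$. Define
$$
g_q:=\exp U\,\exp(sY)\,\exp V,\qquad\text{where}\quad U:=U^\perp+a\eta t\,\sigma(u)\,e\quad\text{and}\quad s:=\eta u .
$$
We shall verify the hypotheses of Lemma~\ref{l: averaging} with $|E|\leq C|Q|/\log(1/\delta)$.

\smallskip\noindent
\textbf{Step 1: expansion on $\Omega$.}
Take $q$ and $q'$ in $Q$, write $\Delta V:=V'-V$ and so on, and set $d:=|\Delta V|+|\Delta U|+t|\Delta s|$. Clearly $|q-q'|\leq d$. We claim that $g_q^{-1}g_{q'}=\exp\xi$, where
\begin{equation}\label{f: BCH}
\xi=\Delta V+\Delta U+(\Delta s)\,Y+O(\vep d).
\end{equation}
Indeed, regard $\xi-\Delta V-\Delta U-(\Delta s)Y$ as a smooth function of the independent variables $V,U,s,V',U',s'$. It vanishes on the diagonal. Its derivatives with respect to $V'$ and $U'$ vanish at the origin, so they are $O(\vep)$. It vanishes identically when $V=U=V'=U'=0$, so its derivative with respect to $s'$ is $O(\vep t)$. Integration along the segment from $(V,U,s)$ to $(V',U',s')$ gives \eqref{f: BCH}.

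Fix $Z$ in $\Omega$, and set $b:=P_ZY$. By \eqref{f: transversal} and \eqref{f: tanh},
$$
\langle b,e\rangle\geq2at\qquad\text{and}\qquad|b|\leq C\,\langle b,e\rangle .
$$
By \eqref{f: BCH}, $P_Z\xi=M+O(\vep d)$, where $M:=\Delta V+\Delta U+(\Delta s)\,b$. Now
$$
\langle M,e\rangle=a\eta t\,(\Delta\sigma+\Delta u)+\big(\langle b,e\rangle-at\big)\,\Delta s .
$$
The two summands have the same sign by Lemma~\ref{l: staircase}~(i). Hence $|M|\geq\langle b,e\rangle\,|\Delta s|/2$. It follows that $t|\Delta s|$ and $|b|\,|\Delta s|$ are at most $C|M|$, and then so is $|\Delta V+\Delta U|$. Since $\Delta V$ and $\Delta U$ are orthogonal, $d\leq C|M|$. Therefore $|P_Z\xi|\geq cd$ if $\vep$ is small. By Lemma~\ref{l: displacement},
$$
|g_q\cdot Z-g_{q'}\cdot Z|\geq c\,|Z-\exp\xi\cdot Z|\geq c\,|q-q'| .
$$

\smallskip\noindent
\textbf{Step 2: compression of $A$.}
Near $o$ we use the chart $(V^*,U^*)\mapsto\exp U^*\exp V^*\cdot o$, defined near the origin of $\frp_1\times\frp_2$. For $V_0$ in $\frp_1$, denote by $(\Theta_1,\Theta_2)(U,s,V_0)$ the co-ordinates of $\exp U\exp(sY)\exp V_0\cdot o$. The smooth map $(\Theta_1-V_0,\Theta_2-U)$ vanishes when $s=0$. It also vanishes when $V_0=0$, because $Y$ is in $\frk$. Thus Taylor's formula gives
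\begin{equation}\label{f: Taylor}
\Theta_1=V_0+O(|s|\,|V_0|),\qquad
\Theta_2=U+s\,\Gamma(V_0)+O\big(|s|\,|V_0|\,(|s|+|U|)\big),
\end{equation}
where $\Gamma(V_0):=\partial_s\Theta_2(0,0,V_0)$ is smooth and $\Gamma(0)=0$.

A point $Z$ of $A$ lies within Riemannian distance $C\delta t$ of $Z_1$. Furthermore $\exp V\cdot Z_1$ is a point $V_0$ of $\frp_1$ with $|V_0|\leq2\vep t$. Recall that $|s|\leq\eta$, $|U|\leq2\eta t$ and $\eta^2=\delta$. By \eqref{f: Taylor}, the co-ordinates $(V^*,U^*)$ of $g_q\cdot Z$ satisfy
$$
V^*=V_0+O(\eta t),\qquad U^*=U+s\,\Gamma(V^*)+O(\delta t).
$$
Set $y(V^*):=\langle\Gamma(V^*),e\rangle/(at)$. We have shown that all the sets $g_q\cdot A$ are contained in the set $E$ defined by
$$
|V^*|\leq C\vep t,\qquad|U^*|\leq C\eta t,\qquad
\operatorname{dist}\Big(\frac{\langle U^*,e\rangle}{a\eta t},\,S_{y(V^*)}\Big)\leq C\eta .
$$
On $E$ we have $|y(V^*)|\leq C\vep\leq1/2$. Fubini's theorem and Lemma~\ref{l: staircase}~(ii) give $|E|\leq C|Q|/\log(1/\delta)$, as required.
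\end{proof}

\section{Statement of the main estimate and proof of Theorem~\ref{t: main}}\label{s: statement}

From now on $\vep$ is the constant in Proposition~\ref{p: Besicovitch}. The main estimate says that $B$ can carry only a small part of an oscillating function away from its support.

\begin{proposition}\label{p: main}
Suppose that $\BX$ is irreducible, that $1<p<2$ and that $B$ is $\BG$-invariant with $\opn{B}{p}\leq1$. Let $0<t\leq1$ and $R>0$. If $f$ is a smooth function supported in $\{|x|\leq\vep t/4\}$, and
\begin{equation}\label{f: quasimode}
\|f\|_2\leq1,\qquad\|(\cL-R^2)f\|_2\leq(1+tR)\,t^{-2},
\end{equation}
then $\|\varpi\,Bf\|_{L^2(\{|x|\geq2t\})}\leq C\,\omega(tR)$.
\end{proposition}

\noindent
The proof is given in Section~\ref{s: packets}.

\begin{proof}[Proof of Theorem~\ref{t: main}]
The adjoint of $B$ has multiplier $\overline{m_B}$ on $\fra^*$, so we may assume that $p<2$. We also assume that $\opn{B}{p}=1$, and write $m$ for $m_B$.

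\smallskip\noindent
\textbf{Splitting of $B$.}
Let $0<s\leq1$. For $z$ in $\BX$, let $\phi_z$ and $\phi'_z$ be smooth nonnegative functions of the distance from $z$, with profiles independent of $z$, chosen as follows. The function $\phi_z$ is supported within distance $s/8$ of $z$, has integral $1$ and is at most $Cs^{-\dim\BX}$. The function $\phi'_z$ is at most $1$, equals $1$ within distance $5s/8$ of $z$, and vanishes beyond distance $7s/8$. Define
$$
B_sf:=\int_\BX\phi'_z\,B(\phi_zf)\wrt z,\qquad B^s:=B-B_s .
$$
These operators are $\BG$-invariant. By H\"older's inequality in $z$,
$$
|\langle B_sf,v\rangle|\leq\int_\BX\|\phi_zf\|_p\,\|\phi'_zv\|_{p'}\wrt z\leq\|\phi_o\|_p\,\|\phi'_o\|_{p'}\,\|f\|_p\,\|v\|_{p'} .
$$
Thus $\opn{B_s}{p}\leq C$, and similarly $\opn{B_s}{2}\leq C$. The Schwartz kernel of $B_s$ is that of $B$ multiplied by $\int\phi'_z(x)\phi_z(x')\wrt z$. Hence the convolution kernel of $B_s$ is supported in $\{|x|\leq s\}$, and that of $B^s$ vanishes in $\{|x|<s/2\}$. Denote the corresponding multipliers by $m_s$ and $m^s$.

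\smallskip\noindent
\textbf{Test functions.}
Fix a nonnegative Schwartz function $\Phi$ on $\fra^*$, of exponential type $\vep/32$, such that $\Phi\geq1$ on the unit ball. Given $\la_0$ in $\fra^*$, set
$$
F(\la):=\sum_{w\in W}\Phi\big(s(w\la-\la_0)\big).
$$
Then $F\geq1$ on $\cB(\la_0,1/s)$ and $|\nabla F|\leq Cs$. By the Paley--Wiener theorem $F=\widetilde f$, where $f$ is a smooth radial function supported in $\{|x|\leq\vep s/32\}$. Let $t:=s/8$ and $R^2:=|\la_0|^2+|\rho|^2$. The multiplier of $\cL-R^2$ is $|\la|^2-|\la_0|^2$, and for each $w$ its absolute value is at most $C(1+tR)\,t^{-2}(1+s|w\la-\la_0|)^2$. By the Plancherel formula and the doubling property, $c\,\nu(\cB(\la_0,1/s))^{-1/2}f$ satisfies \eqref{f: quasimode}.

Suppose that $T$ is an invariant operator with $\opn{T}{p}\leq C$ whose kernel vanishes in $\{|x|<s/2\}$. Then $Tf$ vanishes in $\{|x|<2t\}$, and Proposition~\ref{p: main} gives
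\begin{equation}\label{f: tested}
\|\varpi\,Tf\|_2\leq C\,\omega(s|\la_0|)\,\nu(\cB(\la_0,1/s))^{1/2}.
\end{equation}

\smallskip\noindent
\textbf{Analysis of $B_s$.}
For $s\leq1/2$ take $T=B_{2s}-B_s$. Then $Tf$ is supported in $\{|x|\leq3s\}$, and its spherical transform is $m_TF$. By \eqref{f: tested} and Lemma~\ref{l: Nikolskii},
$$
|m_TF(\la_0)|+s^{-1}|\nabla(m_TF)(\la_0)|\leq C\,\omega(s|\la_0|).
$$
Therefore $|\nabla(m_{2s}-m_s)(\la_0)|\leq Cs\,\omega(s|\la_0|)$. The function $m_s$ is bounded by $C$ on $\fra^*$ and has exponential type $s$. By Bernstein's inequality, $\nabla m_s$ tends to $0$ uniformly as $s$ tends to $0$. We may thus sum over dyadic scales, and \eqref{f: omega} gives
\begin{equation}\label{f: local}
|\nabla m_s(\la)|\leq C\sum_{j\geq1}2^{-j}s\;\omega(2^{-j}s|\la|)\leq Cs\,\omega(s|\la|)
\qquad\forall\la\in\fra^*\quad\forall s\in(0,1].
\end{equation}

\smallskip\noindent
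\textbf{Analysis of $B^s$.}
Take $T=B^s$. By \eqref{f: tested} and the Plancherel formula,
\begin{equation}\label{f: global}
\int_{\cB(\la_0,1/s)}|m^s|^2\wrt\nu\leq C\,\omega(s|\la_0|)^2\,\nu(\cB(\la_0,1/s)).
\end{equation}
When $s=1$ we also need a pointwise bound. Write $B^1f=\sum_{j\geq1}v_j$, where $v_j$ is the restriction of $B^1f$ to $\{j-1\leq|x|<j\}$. The doubling property gives $\nu(\cB(\la_0,1))\leq Cj^{2N}\nu(\cB(\la_0,1/j))$ for some $N$. By \eqref{f: tested} and Lemma~\ref{l: Nikolskii},
$$
|\widetilde v_j(\la_0)|+|\nabla\widetilde v_j(\la_0)|\leq C\,j^{N+1}\,\e^{-c_0\gamma j}\,\omega(|\la_0|).
$$
The same bound holds in $\cB(\la_0,1)$, so the series $m^1F=\sum_j\widetilde v_j$ may be differentiated term by term. We obtain
\begin{equation}\label{f: global pointwise}
|m^1(\la_0)|+|\nabla m^1(\la_0)|\leq C\,\omega(|\la_0|).
\end{equation}

\smallskip\noindent
\textbf{Conclusion.}
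Part (i) follows from \eqref{f: global pointwise} and \eqref{f: local} with $s=1$. To prove (ii) for $h\geq1$, take $s=1/h$ and write $m-m_s(\la_0)=[m_s-m_s(\la_0)]+m^s$. By \eqref{f: local} the first term is at most $C\omega(|\la_0|/h)$ on $\cB(\la_0,h)$, and the second is controlled by \eqref{f: global}. For $h<1$, part (i) and \eqref{f: omega} give $\osc(m;\la_0,h)\leq Ch\,\omega(|\la_0|)\leq C\omega(|\la_0|/h)$.
\end{proof}

\begin{remark}\label{r: reducible}
Suppose that $\BX=\BX'\times\BX''$, where $\BX'$ is irreducible. For real $\la''$, let $B_{\la''}$ be the operator on $L^2(\BX')$ with multiplier $m_B(\cdot,\la'')$. Fix test functions $f'$ and $v'$ on $\BX'$. The form $\langle B(f'\otimes f''),v'\otimes v''\rangle$ defines an invariant operator on $L^p(\BX'')$ with norm at most $\opn{B}{p}\|f'\|_p\|v'\|_{p'}$, and its multiplier is $\la''\mapsto\langle B_{\la''}f',v'\rangle$. A multiplier is bounded by the norm of its operator, so $\opn{B_{\la''}}{p}\leq\opn{B}{p}$. Thus Theorem~\ref{t: main} applies to $m_B(\cdot,\la'')$, uniformly in $\la''$.
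\end{remark}

\section{Analysis of $B$ on approximate eigenfunctions}\label{s: packets}

In this section we prove Proposition~\ref{p: main}, and we keep its assumptions. Define $D_t:\frg\to\frg$ by $D_t\xi:=\xi_\frk+t\,\xi_\frp$. The rescaled bracket $D_t^{-1}[D_t\xi,D_t\xi']$ is bounded uniformly for $t$ in $(0,1]$. Consequently
\begin{equation}\label{f: rescaled}
D_t^{-1}\Ad(\exp D_t\xi)\,D_t=I+O(|\xi|)\qquad\text{for }|\xi|\leq1,
\end{equation}
uniformly in $t$. Denote by $\Pi_x$ the orthogonal projection of $\frg$ onto $D_t^{-1}\frk_x$. For $\zeta$ in $\frg\setminus\{0\}$ set
$$
\cN(\zeta,\delta):=\{x\in\BX:|\Pi_x\zeta|\leq\delta\,|\zeta|\}.
$$

\begin{lemma}\label{l: thin}
If $\delta$ is sufficiently small and $v$ vanishes outside $\cN(\zeta,\delta)\cap\{|x|\leq\vep t/2\}$, then
$$
\|\varpi\,Bv\|_{L^2(\cN(\zeta,\delta)\cap\{|x|\geq3t/2\})}\leq C\,[\log(1/\delta)]^{-\gamma}\,\|v\|_2 .
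$$
Neither $C$ nor the threshold for $\delta$ depends on $\zeta$ or $t$.
\end{lemma}

\begin{proof}
We may assume that $\cN(\zeta,\delta)$ contains a point $x_0$ with $|x_0|\leq\vep t/2$. Write $x_0=g\cdot o$, where $g=(\exp V)k$ with $V$ in $\frp$, $|V|\leq t$, and $k$ in $\BK$. Let $\zeta'$ be the image of $\zeta$ under the transpose of $D_t^{-1}\Ad(g)D_t$. Since $\Ad(k)$ commutes with $D_t$, this operator and its inverse are uniformly bounded by \eqref{f: rescaled}. As $\frk_{g\cdot x}=\Ad(g)\frk_x$, we get
$$
g^{-1}\cdot\cN(\zeta,\delta)\subset\cN(\zeta',C\delta).
$$
In particular $o$ is in $\cN(\zeta',C\delta)$, that is, $|\zeta'_\frk|\leq C\delta|\zeta'|$. We choose $k$ so that $\zeta'_\frp$ lies in $\overline{\fra^+}$, and we rescale $\zeta'$ so that $H:=\zeta'_\frp$ is a unit vector. Let $\beta$ be the simple root associated to $H$ by Lemma~\ref{l: Levi}~(i).

Suppose that $Z$ is in $\cN(\zeta',C\delta)$. By Lemma~\ref{l: displacement} and \eqref{f: tanh}, every unit vector $Y$ in $\frk$ satisfies
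$$
\big|\langle\zeta'_\frk,Y\rangle+t^{-1}\langle H,\tanh(\ad Z)Y\rangle\big|\leq C\delta\,\big[1+t^{-1}\min(|Z|,1)\big].
$$
Thus $|\tanh(\ad Z)H|\leq C\delta\,[t+\min(|Z|,1)]$. By \eqref{f: tanh} and Lemma~\ref{l: Levi}~(i),
$$
|Z_2|\leq C\delta\,(t+|Z|).
$$
Now $g^{-1}$ changes distances from $o$ by at most $\vep t/2$, and hence changes $\varpi$ by a bounded factor. It therefore maps the two sets in the statement into the sets $A$ and $\Omega$ of Proposition~\ref{p: Besicovitch}, with $C\delta$ in place of $\delta$. That proposition and the invariance of $B$ complete the proof.
\end{proof}

We now define the wave packet transform. Let $0<r<\vep/4$. Choose a smooth real function $\psi$ on $\frg$, supported in $\{|\xi|\leq r\}$, with $\|\psi\|_2=1$ and $\|\nabla\psi\|_2\leq C/r$. Write $g_\xi:=\exp(D_t\xi)$. For a smooth function $v$ on $\BX$ set
$$
v_\zeta(x):=(2\pi)^{-\dim\frg/2}\int_\frg\e^{-i\langle\zeta,\xi\rangle}\,\psi(\xi)\,v(g_\xi\cdot x)\wrt\xi\qquad\forall\zeta\in\frg .
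$$
We also set
$$
\xi^\sharp v(x):=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}v(g_{s\xi}\cdot x),\qquad
\nabla^\sharp v:=\sup_{|\xi|\leq1}|\xi^\sharp v|,\qquad
\cE(v):=r^{-1}\|\varpi v\|_2+r\,\|\varpi\nabla^\sharp v\|_2 .
$$
Denote by $\wpn{\,\cdot\,}$ the $L^2$ norm on $\frg\times\BX$ with respect to $\varpi(x)^2\wrt\zeta\wrt x$. If $|\xi|\leq r$, then $|g_\xi\cdot o|\leq rt$, so $|g_\xi\cdot x|$ differs from $|x|$ by at most $rt$ for every $x$. By the Plancherel formula on $\frg$,
\begin{equation}\label{f: isometry}
\wpn{v_\zeta}\leq C\,\|\varpi v\|_2,\qquad
\|\varpi v\|_{L^2(\{|x|\geq2t\})}\leq C\,\wpn{\One_{\{|x|\geq3t/2\}}\,v_\zeta}.
\end{equation}

\begin{lemma}\label{l: packets}
The following hold:
\begin{enumerate}
\item[(i)] $\wpn{(\xi_0^\sharp v)_\zeta-i\langle\zeta,\xi_0\rangle\,v_\zeta}\leq C\,\cE(v)$ for every unit vector $\xi_0$ in $\frg$;
\item[(ii)] $\wpn{\,|\Pi_x\zeta|\,v_\zeta(x)}\leq C\,\cE(v)$.
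\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $x$, the function $i\langle\zeta,\xi_0\rangle v_\zeta(x)$ is the Fourier transform of $\partial_{\xi_0}[\psi(\xi)v(g_\xi\cdot x)]$. By the formula for the differential of the exponential map, $\partial_{\xi_0}[v(g_\xi\cdot x)]=(\xi_1^\sharp v)(g_\xi\cdot x)$, where
$$
\xi_1=\int_0^1D_t^{-1}\Ad(g_{s\xi})D_t\,\xi_0\wrt s=\xi_0+O(r)
$$
by \eqref{f: rescaled}. Hence $\partial_{\xi_0}[\psi(\xi)v(g_\xi\cdot x)]$ differs from $\psi(\xi)\,(\xi_0^\sharp v)(g_\xi\cdot x)$ by at most a constant times
\begin{equation}\label{f: error}
|\nabla\psi(\xi)|\,|v(g_\xi\cdot x)|+r\,|\psi(\xi)|\,\nabla^\sharp v(g_\xi\cdot x).
\end{equation}
The $L^2$ norm of \eqref{f: error} with respect to $\varpi(x)^2\wrt\xi\wrt x$ is at most $C\cE(v)$. This proves (i).

Now suppose that $D_t\xi_0$ is in $\frk_x$. Then $\Ad(g_\xi)D_t\xi_0$ is in the isotropy algebra of $g_\xi\cdot x$, so its Killing field vanishes at that point. By \eqref{f: rescaled}, $|(\xi_0^\sharp v)(g_\xi\cdot x)|\leq Cr\,\nabla^\sharp v(g_\xi\cdot x)$. In this case, therefore, $\partial_{\xi_0}[\psi(\xi)v(g_\xi\cdot x)]$ is itself dominated by \eqref{f: error}. To obtain (ii), apply the Plancherel formula for fixed $x$, sum over an orthonormal basis of $D_t^{-1}\frk_x$, and integrate in $x$.
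\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: main}]
Set $\tau:=tR$. By Corollary~\ref{c: basic} we may assume that $\tau$ is large. Choose $r:=\tau^{-1/2}$ and $\delta:=\tau^{-1/8}$. Each $f_\zeta$ is supported in $\{|x|\leq\vep t/2\}$, where $\varpi\asymp1$. Since $B$ is invariant, $Bf$ is smooth, $(Bf)_\zeta=Bf_\zeta$ and $\xi^\sharp Bf=B\xi^\sharp f$. By \eqref{f: isometry} it suffices to prove that
\begin{equation}\label{f: goal}
\wpn{\One_{\{|x|\geq3t/2\}}\,Bf_\zeta}\leq C\,(\log\tau)^{-\gamma}.
\end{equation}

By \eqref{f: quasimode}, $\|\cL f\|_2\leq3R^2$. Integration by parts and Bochner's formula then give $\|\nabla f\|_2\leq CR$ and $\|\nabla^2f\|_2\leq CR^2$. If $|\xi|\leq1$, then on the support of $f$ the vector field $\xi^\sharp$ has length $O(t)$ and bounded covariant derivative. Hence $\|\xi^\sharp f\|_2\leq C\tau$ and $\|\nabla^\sharp\xi^\sharp f\|_2\leq C\tau^2$. Together with Corollary~\ref{c: basic}, this yields
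\begin{equation}\label{f: energies}
\cE(f)+\cE(Bf)\leq C\tau^{1/2},\qquad\cE(\xi^\sharp f)\leq C\tau^{3/2}.
\end{equation}

\smallskip\noindent
\textbf{The region $|\zeta|\leq\tau^{7/8}$.}
Let $\{\xi_j\}$ be the union of orthonormal bases of $\frp$ and $\frk$. The Casimir operator acts on $\BX$ as $-\cL$, so $t^2\cL=\sum_ja_j(\xi_j^\sharp)^2$, where each $a_j$ is $-1$ or $t^2$. Thus
$$
\tau^2f=\sum_ja_j\,\xi_j^\sharp(\xi_j^\sharp f)-t^2(\cL-R^2)f .
$$
Apply Lemma~\ref{l: packets}~(i) to $v=\xi_j^\sharp f$, and use \eqref{f: isometry}, \eqref{f: energies} and \eqref{f: quasimode}. We obtain
$$
\tau^2\,\wpn{\One_{\{|\zeta|\leq\tau^{7/8}\}}f_\zeta}\leq C\,\big(\tau^{7/8}\,\tau+\tau^{3/2}+\tau\big).
$$
By Corollary~\ref{c: basic}, this region contributes at most $C\tau^{-1/8}$ to \eqref{f: goal}.

\smallskip\noindent
\textbf{The region $|\zeta|>\tau^{7/8}$.}
Let $\chi_\zeta$ be the characteristic function of $\cN(\zeta,\delta)$, and write
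$$
Bf_\zeta=(1-\chi_\zeta)\,(Bf)_\zeta+\chi_\zeta\,B\big[(1-\chi_\zeta)f_\zeta\big]+\chi_\zeta\,B[\chi_\zeta f_\zeta].
$$
Outside $\cN(\zeta,\delta)$ we have $|\Pi_x\zeta|>\tau^{3/4}$. By Lemma~\ref{l: packets}~(ii) and \eqref{f: energies}, the first term contributes at most $C\tau^{-1/4}$. So does the second, by Corollary~\ref{c: basic} and the same two results. To the third term we apply Lemma~\ref{l: thin} for each $\zeta$. Its contribution is at most $C(\log\tau)^{-\gamma}\,\wpn{f_\zeta}\leq C(\log\tau)^{-\gamma}$.

This proves \eqref{f: goal}, and the proposition.
\end{proof}

\section{Consequences and sharpness}\label{s: consequences}

\subsection{Multipliers of Marcinkiewicz type}

\begin{proof}[Proof of Corollary~\ref{c: Marc}]
The function $m$ is Weyl-invariant. By the choice of $A$, each factor in \eqref{f: example} is holomorphic on $T_1$, and is a symbol of order $0$ there in the variable $\langle\alpha,\la\rangle=\sum_in_i\la_i$. Here the $n_i$ are nonnegative integers. The derivative $\partial_{\la_i}$ affects only the factors with $n_i\geq1$. For these, $1+|\langle\alpha,\la\rangle|\geq c\,(1+|\la_i|)$ when $\operatorname{Re}\la$ is in $\overline{\fra^+}$. Thus \eqref{f: Marc} follows from Leibniz's rule.

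The operator with multiplier $m$ acts only on the chosen factor, so we may assume that $\BX$ is irreducible. Since $\ell\geq2$, there is a nonzero $H$ in $\overline{\fra^+}$ that is annihilated by $\alpha_1$ and by no other root in $\Sigma_0^+$. Then
$$
\lim_{R\to\infty}m(RH+\la)=\frac{\langle\alpha_1,\la\rangle^2}{A^2+\langle\alpha_1,\la\rangle^2}\qquad\forall\la\in\fra^* .
$$
If $m$ were an $L^p$ multiplier for some $p\neq2$, this limit would be independent of $\la$, by Theorem~\ref{t: main}~(i).
\end{proof}

\begin{remark}
A different choice of singular hyperplanes does not help. On an irreducible space of rank at least two, the last argument applies with $\Sigma_0^+$ replaced by the Weyl orbit of any nonzero vector. One takes for $H$ a generic point of the hyperplane orthogonal to that vector.
\end{remark}

\subsection{Rational multipliers}
We shall use the following special case of Anker's multiplier theorem \cite{A}. For $1<q<2$ there exist $N$ and $C$ with this property: if $m_B$ is holomorphic in a neighbourhood of $\overline{T_q}$ and $|\partial^Im_B(\la)|\leq M(1+|\la|)^{-|I|}$ on $\overline{T_q}$ for $|I|\leq N$, then $\opn{B}{q}\leq CM$.

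In the next proof constants may depend on $m$. We denote by $\mu(\la,h)$ the mean of $m$ on $\cB(\la,h)$ with respect to $\nu$. By the doubling property,
\begin{equation}\label{f: means}
|\mu(\la',h)-\mu(\la,2h)|\leq C\osc(m;\la,2h)\qquad\text{if }|\la-\la'|\leq h .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t: rational}]
First we prove (i). We may assume that $\theta<1$. Sum \eqref{f: means} over dyadic radii, and recall that $m$ and $\nabla m$ are bounded on $\fra^*$. This gives
\begin{equation}\label{f: Holder}
|m(\la)-m(\la')|\leq C\,\Big[\frac{|\la-\la'|}{1+|\la|}\Big]^\theta\qquad\forall\la,\la'\in\fra^* .
\end{equation}
Set $\chi_0(\la):=\e^{-\langle\la,\la\rangle}$ and $\chi_j(\la):=\chi_0(2^{-j}\la)-\chi_0(2^{1-j}\la)$ for $j\geq1$, so that $\sum_j\chi_j=1$. On any tube with bounded base, and for every $M$,
$$
|\partial^I\chi_j(\la)|\leq C\,2^{-j|I|}(1+2^{-j}|\la|)^{-M},\qquad
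|\chi_j(\la)|\leq C\min\Big(\frac{1+|\la|}{2^j},\frac{2^j}{1+|\la|}\Big).
$$
Let $G_h$ be the multiple of $\chi_0(\cdot/h)$ with integral $1$. For $k\geq0$ define the Weyl-invariant function
$$
m_k:=\sum_{j\leq k}\chi_j\,m+\sum_{j>k}\chi_j\,(m*G_{2^{j-k}}).
$$
By \eqref{f: Holder}, on $\fra^*$ we have
$$
|m-m_k|\leq C\sum_j|\chi_j|\,\big[2^{j-k}/(1+|\la|)\big]^\theta\leq C\,2^{-k\theta}.
$$
Choose $q<2$ such that $\overline{T_q}$ is contained in the open tube where $m$ is bounded and holomorphic. On $\overline{T_q}$ the derivatives of order $I$ of the coefficient of $\chi_j$ are $O(2^{(k-j)|I|})$, in both sums. Therefore $|\partial^Im_k(\la)|\leq C\,2^{k|I|}(1+|\la|)^{-|I|}$ on $\overline{T_q}$. By Anker's theorem, the operator with multiplier $m_k$ has norm $O(2^{kN})$ on $L^q$. The operator with multiplier $m_{k+1}-m_k$ has norm $O(2^{-k\theta})$ on $L^2$. By interpolation and duality, the operator series corresponding to $m_0+\sum_k(m_{k+1}-m_k)$ converges in norm on $L^p$ for all $p$ near $2$.

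Next we prove (ii). Suppose that $m=P/Q$ is bounded and holomorphic in a tube, and extends continuously to the sphere at infinity. Then
$$
\kappa(s):=\sup\big\{|m(\la)-m(\la')|:\la,\la'\in\fra^*,\ |\la-\la'|\leq s|\la|\big\}
$$
is bounded and tends to $0$ with $s$. It is semialgebraic by the Tarski--Seidenberg theorem, so $\kappa(s)\leq Cs^\theta$ for some $\theta>0$ \cite[Chapter~2]{BCR}. Since $\osc(m;\la,h)\leq\kappa(h/|\la|)$, part (i) applies.

Conversely, suppose that $m=P/Q$ is an $L^p$ multiplier, with $p\neq2$. It is bounded and holomorphic in $T_p$ by the theorem of Clerc and Stein. We claim that
\begin{equation}\label{f: rational}
|m(\la)-\mu(\la,h)|\leq C\,\omega(|\la|/h).
\end{equation}
Let $d$ be the larger of the degrees of $P$ and $Q$. Denote by $P_j$ and $Q_j$ the homogeneous parts of degree $j$ of $P(\la+\cdot)$ and $Q(\la+\cdot)$, and by $\|\cdot\|$ the supremum norm on the unit ball. By Markov's inequality and the doubling property, the supremum of a polynomial of degree at most $d$ on a ball is comparable to its quadratic $\nu$-mean on that ball. Apply this on $\cB(\la,b)$, where $0<b\leq h$, to the polynomial $P-\mu(\la,b)Q=[m-\mu(\la,b)]\,Q$. By Theorem~\ref{t: main}~(ii),
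$$
b^j\,\|P_j-\mu(\la,b)\,Q_j\|\leq C\,\omega(|\la|/h)\,\max_i\,b^i\|Q_i\|\qquad\forall j\in\{0,\dots,d\}.
$$
The interval $(0,h]$ is the union of at most $d+1$ relatively closed intervals, on each of which the maximum is attained by one fixed index $j$. If $b$ and $b'$ lie in the same interval, then the inequality for that index gives $|\mu(\la,b)-\mu(\la,b')|\leq C\omega(|\la|/h)$. Since $\mu(\la,b)$ tends to $m(\la)$ as $b$ tends to $0$, the claim follows.

By \eqref{f: rational}, \eqref{f: means} and Theorem~\ref{t: main}~(ii),
$$
|m(\la)-m(\la')|\leq C\,\omega\big(|\la|/|\la-\la'|\big)\qquad\text{if }0<|\la-\la'|\leq|\la|/2 .
$$
Thus the functions $H\mapsto m(RH)$, $R>0$, are equicontinuous on the unit sphere. They converge pointwise as $R$ tends to infinity, because $m$ is a bounded rational function on each ray. Hence they converge uniformly, and $m$ extends continuously to the sphere at infinity.
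\end{proof}

\subsection{The hyperbolic plane}

\begin{proposition}\label{p: sharp}
Suppose that $\BX$ is the hyperbolic plane and that $p$ is in $[4/3,4]\setminus\{2\}$. Then in neither part of Theorem~\ref{t: main} can the rate $\omega$ be replaced by a function that is $o(\omega)$ at infinity.
\end{proposition}

\begin{proof}
We use H\"ormander's form of the Carleson--Sj\"olin theorem \cite[Section~1]{Ho2}. Consider an integral operator in the plane with kernel $\e^{iR\phi(x,x')}b(x,x')$, where $b$ is smooth with compact support and $\phi$ is smooth and real. Assume that on the support of $b$ the map $x'\mapsto\nabla_x\phi(x,x')$ has rank one and traces a curve with nonvanishing curvature. Then, for $2\leq p\leq4$, the norm of the operator on $L^p$ is $O\big(R^{-1/2}(\log R)^{1/2-1/p}\big)$. The Riemannian distance satisfies this assumption off the diagonal, because the curve is the unit circle of the cotangent plane.

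Normalise the curvature to be $-1$. Fix a nonzero function $a\geq0$ in $C_c^\infty((1,2))$, and let $B_R$ be the operator of convolution with $R^{1/2}a(|x|)\,\e^{iR|x|}$. By localisation to balls of fixed radius, invariance and duality, $\opn{B_R}{p}\leq C(\log R)^\gamma$. For $1\leq r\leq2$ the spherical functions satisfy
$$
\varphi_\la(r)=\Big[\frac2{\pi\la\sinh r}\Big]^{1/2}\cos(\la r-\pi/4)+O(\la^{-3/2})\qquad\text{as }\la\to+\infty .
$$
Therefore, locally uniformly for $s$ in $\BR$,
$$
\lim_{R\to\infty}m_{B_R}(R+s)=\sqrt{2\pi}\,\e^{i\pi/4}\int_1^2a(r)\,(\sinh r)^{1/2}\,\e^{-isr}\wrt r .
$$
The limit is a nonconstant entire function of $s$. Hence $\osc(m_{B_R};R,1)$ and $\sup_{|s|\leq1}|m_{B_R}'(R+s)|$ stay bounded away from $0$, while $\opn{B_R}{p}\,\omega(R)$ stays bounded.
\end{proof}

\end{document}
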